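\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,10in}]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Dimension-free regularity for the $p$-Poisson equation]{A dimension-free gradient exponent and the $C^{p'}$ conjecture for the $p$-Poisson equation with large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

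\begin{document}

\begin{abstract}
We prove that there is an absolute constant $K$ such that, for every $p\ge3$ and in every dimension, $p$-harmonic functions are of class $C^{1,\alpha}$ with $\alpha=(\log p)^{-K}$. Consequently there is one number $p_0$, independent of the dimension, such that for $p\ge p_0$ the solutions of
$$-\dv(|\nabla u|^{p-2}\nabla u)=f\in L^\infty$$
have the optimal regularity $C^{1,\frac1{p-1}}$ predicted by the $C^{p'}$ conjecture. In the same range we obtain the optimal regularity up to the boundary for operators with variable coefficients, under Dirichlet or Neumann conditions. This extends the planar results of \cite{H} for bounded right-hand sides to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the best H\"older exponent for the gradient of solutions to
\begin{equation}\label{e0}
-\dv(|\nabla u|^{p-2}\nabla u)=f\in L^\infty
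\end{equation}
in $\R^n$. For $p=2$ every exponent below $1$ is attained. For $p>2$ there is a stronger obstruction: with $p'=p/(p-1)$, the function $|x|^{p'}$ solves \eqref{e0} with a constant right-hand side, and its gradient is no better than $C^{1/(p-1)}$. This example is expected to be the worst one.

\medskip
\noindent\textbf{Conjecture} ($C^{p'}$ conjecture). For $n\ge2$ and $p>2$, every weak solution of \eqref{e0} belongs to $C^{1,\frac1{p-1}}_{loc}$.
\medskip

The classical theory \cite{Ur,Di,Le,Tk} gives some exponent depending on $n$ and $p$. The conjecture is equivalent to an estimate for $p$-harmonic functions with an exponent strictly above $1/(p-1)$; see \cite{ATU2} for one implication and \cite{MWZ2} for the other. In the plane such an estimate comes from quasiregular mappings \cite{IM,BK}. The planar conjecture was proved by Ara\'ujo, Teixeira and Urbano \cite{ATU} (see also \cite{LiLi}), and Haque \cite{H} established its boundary versions.

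For $n\ge3$ the progress is recent. Lee and Lee \cite{LL} proved the conjecture for $2<p<2+\eps_n$, and Oh \cite{Oh} proved it for axially symmetric solutions. Ma, Wang and Zhu \cite{MWZ} proved it for $p\ge p_0(n)$, by showing that entire $p$-harmonic functions of growth $1+B/(p-1)$ are affine when $p\ge p_0(n,B)$. Both ranges of $p$ depend on the dimension, so these results do not provide a single $p>2$ for which the conjecture holds in all dimensions.

We show that the gradient of a $p$-harmonic function is H\"older continuous with the exponent $(\log p)^{-K}$, where $K$ is absolute. The exponent does not depend on $n$, and for large $p$ it exceeds every negative power of $p$. The conjecture follows for all $p\ge p_0$ and all $n$.

The starting point is that $U(x,s)=\max_{\overline B_s(x)}u$ satisfies the \emph{linear} inequality
$$\Delta_xU+(p-2)\,U_{ss}\ge0 .$$
This lets us average in $x$ against Gaussian measures, whose Poincar\'e constant does not depend on $n$. From these averages we build a function that replaces $|x|^2$ in localization arguments and has Laplacian at most $p-2$ instead of $2n$. We show that a slowly growing entire solution is almost affine on the sublevel sets of this function. We then carry this flatness through about $\log p$ dyadic scales, until the Laplacian in the equation is strong enough to exclude a small gradient.

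Several ideas are borrowed. The overall plan, in which slow growth gives flatness and a doubling of variables \cite{IL} then contradicts a small gradient at the origin, is that of \cite{MWZ}. The inequality for $U$ is a finite-$p$ counterpart of the convexity of $s\mapsto\max_{B_s}u$ for infinity harmonic functions \cite{CEG}, and it reflects the splitting of the operator used in \cite{PS}. The anisotropic scaling in Section~\ref{s5} is due to Evans and Savin \cite{ES}. Lemma~\ref{three} adapts the three-point estimate of \cite{OAI}, where $C^{1,\alpha}$ estimates with a dimension-dependent exponent are proved for infinity harmonic functions.

Section 2 recalls known results and states ours. Section 3 deduces them from two auxiliary theorems on flat solutions, which are proved in Sections 4 and 5.

\section{Preliminaries and statements of the main results}

We write $B_r^+=B_r\cap\{x_n>0\}$, $B_r'=B_r\cap\{x_n=0\}$ and
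$$\kappa=p-2 .$$
A constant is \emph{absolute} if it depends on nothing, in particular not on $n$ or $p$. A $p$-harmonic function is of class $C^1$, and it obeys the strong maximum principle and Hopf's lemma \cite{V}. Where $\nabla u\ne0$ it is smooth and satisfies
\begin{equation}\label{nd}
\Delta u+\kappa\,u_{\nu\nu}=0,\qquad \nu=\nabla u/|\nabla u| .
\end{equation}
We use the following estimate of \cite{Di,Tk} in the interior and of \cite{Li} at the boundary.

\begin{prop}\label{known}
Let $m\ge0$, $0<\gamma<1$, and let $D$ be $B_1$ or $B_1^+$. Let $\mathbf A(x,\xi)$ be $C^1$ in $\xi$, with $|\mathbf A(x,0)|\le L$ and
\begin{gather*}
\langle\partial_\xi\mathbf A\,\zeta,\zeta\rangle\ge L^{-1}|\xi|^m|\zeta|^2,\qquad |\partial_\xi\mathbf A|\le L|\xi|^m,\\
|\mathbf A(x,\xi)-\mathbf A(y,\xi)|\le L(1+|\xi|)^{m+1}|x-y|^\gamma .
\end{gather*}
Let $-\dv\mathbf A(x,\nabla u)=f$ weakly in $D$, with $|u|,|f|\le L$. If $D=B_1^+$, assume that on $B_1'$ either $u=\phi$ with $\|\phi\|_{C^{1,\gamma}}\le L$, or $\mathbf A^n(x,\nabla u)=\phi$ with $\|\phi\|_{C^\gamma}\le L$. Then $\|u\|_{C^{1,\beta}(\overline{D\cap B_{3/4}})}\le C$, where $\beta>0$ and $C$ depend only on $n,m,\gamma,L$.
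\end{prop}

Our first two results concern the homogeneous equation.

\begin{theorem}\label{liou}
There is an absolute constant $K>0$ with the following property. Let $n\ge2$, $p\ge3$ and
$$\alpha_p=(\log p)^{-K}.$$
If $u$ is $p$-harmonic in $\R^n$ and $|\nabla u(x)|\le M(1+|x|)^{\alpha_p}$ for some $M$, then $u$ is affine.
\end{theorem}

\begin{theorem}\label{main1}
Let $n\ge2$ and $p\ge3$. Every bounded $p$-harmonic function in $B_1\subset\R^n$ satisfies
$$\|u\|_{C^{1,\alpha_p}(B_{1/2})}\le C(n,p)\|u\|_{L^\infty(B_1)} .$$
\end{theorem}

Fix an absolute $p_0\ge3$ such that $\alpha_p>1/(p-1)$ for all $p\ge p_0$.

\begin{theorem}\label{main2}
The $C^{p'}$ conjecture holds for all $p\ge p_0$ and all $n\ge2$. A bounded weak solution of \eqref{e0} in $B_1$ satisfies
$$\|u\|_{C^{1,\frac1{p-1}}(B_{1/2})}\le C(n,p)\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).$$
\end{theorem}

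At the boundary we have the following result.

\begin{theorem}\label{main3}
Let $p\ge p_0$, $n\ge2$ and $\gamma=1/(p-1)$. Let $\Om\subset\R^n$ be a $C^{1,\gamma}$ domain with outer normal $\mathbf n$, and let $x_0\in\partial\Om$. Let $A\in C^\gamma(\overline\Om)$ be symmetric and uniformly elliptic, and let $f\in L^\infty$. Suppose that $u$ is a bounded weak solution of
\begin{equation}\label{e1}
-\dv\big(\langle A\nabla u,\nabla u\rangle^{\frac{p-2}2}A\nabla u\big)=f
\end{equation}
in $\Om\cap B_{r_0}(x_0)$, and that on $\partial\Om\cap B_{r_0}(x_0)$ either
$$u=g\in C^{1,\gamma}\qquad\text{or}\qquad\langle A\nabla u,\nabla u\rangle^{\frac{p-2}2}\langle A\nabla u,\mathbf n\rangle=|g|^{p-2}g,\quad g\in C^\gamma .$$
Then $u\in C^{1,\gamma}(\overline{\Om\cap B_{r_0/2}(x_0)})$.
\end{theorem}

\begin{remark}
The example $|x|^{p'}$ shows that the exponent in Theorems \ref{main2} and \ref{main3} is optimal. We do not claim this for $\alpha_p$: the optimal planar exponent \cite{IM} tends to $1/3$ as $p\to\infty$. The constants $K$ and $p_0$ can be computed from the proof, but they are very large. We do not settle the conjecture for $2<p<p_0$.
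\end{remark}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{liou}}
The following notion of flatness does not involve the dimension.

\begin{definition}\label{flat}
A \emph{gauge} is a smooth function $\chi\ge0$ on $\R^n$ such that
$$\chi(0)<1,\qquad D^2\chi\le2I\ \text{ in }\R^n,\qquad \Delta\chi\le\kappa\ \text{ in }\{\chi<16\}.$$
We put $\Om_r=\{\chi<r^2\}$. An entire $p$-harmonic function $u$ is \emph{$\eps$-flat} in the unit direction $e$ if, for some gauge,
$$|\nabla u|\le1\ \text{ in }\Om_4,\qquad u(x+e)-u(x-e)\ge2-\eps\ \text{ for }x\in\Om_3 .$$
\end{definition}

Let $u$ be as in Theorem \ref{liou}, and suppose that $\nabla u$ is unbounded. By Theorem \ref{T4} below, some rescaling $\tilde u$ of $u$ is $\alpha_p^{c_1}$-flat and has $|\nabla\tilde u(0)|\le1/4$, provided $\alpha_p\le\alpha_*$. By Theorem \ref{T5}, $|\nabla\tilde u(0)|\ge1/2$ provided $\alpha_p^{c_1}\le c_2(\log p)^{-720}$. The constants $\alpha_*,c_1,c_2$ are absolute and $\log p\ge\log3>1$. So both provisos hold for all $p\ge3$ if $K$ is a large absolute constant, and we have a contradiction.

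Hence $\nabla u$ is bounded. Applying Proposition \ref{known} to $(u(Rx)-u(0))/R$ and letting $R\to\infty$ shows that $\nabla u$ is constant.\qed

\subsection{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}
We first extend Theorem \ref{liou} to a half-space.

\begin{lemma}\label{half}
Let $p\ge3$ and $0<\gamma<\alpha_p$. Let $v$ be $p$-harmonic in $\{x_n>0\}$ and $C^1$ up to the boundary, with $|\nabla v|\le M(1+|x|)^\gamma$. If on $\{x_n=0\}$ either $v$ is affine or $|\nabla v|^{p-2}v_{x_n}$ is constant, then $v$ is affine.
\end{lemma}

\begin{proof}
Assume $v(0)=0$ and put $m(R)=\sup_{B_R^+}|\nabla v|$. If $m$ is bounded, apply Proposition \ref{known} to $v(Rx)/R$ and let $R\to\infty$.

Otherwise let $R_k$ maximize $m(R)R^{-\alpha_p}$ on $[k,\infty)$. By Proposition \ref{known}, a subsequence of $v(R_kx)/(R_km(R_k))$ converges in $C^1_{loc}$ to a solution $v_\infty$ with zero Dirichlet or Neumann data. It satisfies $\nabla v_\infty(0)=0$, $\sup_{B_1^+}|\nabla v_\infty|=1$ and $|\nabla v_\infty|\le(1+|x|)^{\alpha_p}$. Its odd or even reflection contradicts Theorem \ref{liou}.
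\end{proof}

We prove the three theorems together by the blow-up method of \cite{Si}. Flattening the boundary preserves the hypotheses of Theorem \ref{main3}. So let $u$ solve \eqref{e1} in $D=B_1$, or in $D=B_1^+$ with one of the two boundary conditions on $B_1'$. For Theorems \ref{main2} and \ref{main3} let $\gamma=1/(p-1)$. For Theorem \ref{main1} let $\gamma=\alpha_p$, $D=B_1$, $A=I$ and $f=0$.

Fix bounds for the ellipticity of $A$ and for the norms of $u,A,f,g$. By Proposition \ref{known}, $|\nabla u|\le C$ in $D\cap B_{3/4}$. With $d(x)=\frac34-|x|$, it suffices to bound
$$Q(x,r)=\Big(\frac{d(x)}r\Big)^\gamma\osc_{D\cap B_r(x)}\nabla u,\qquad x\in D\cap B_{3/4},\quad 0<r\le d(x),$$
uniformly in this class. The stated forms of the estimates then follow by homogeneity.

If there is no such bound, choose solutions $u_j$ and numbers $\rho_j>0$ for which the finite supremum of $Q$ over $r\ge\rho_jd(x)$ exceeds $j$. Choose $(x_j,r_j)$ attaining at least half of it, and let $\omega_j$ be the oscillation of $\nabla u_j$ in $D\cap B_{r_j}(x_j)$. Then $r_j/d(x_j)\to0$ and $\eps_j:=r_j^\gamma/\omega_j\to0$. Put
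$$v_j(y)=\frac{u_j(x_j+r_jy)-u_j(x_j)}{r_j\omega_j},\qquad q_j=\nabla v_j(0).$$
The oscillation of $\nabla v_j$ in the part of $B_1$ where it is defined equals $1$. Moreover $|\nabla v_j-q_j|\le2(1+|y|)^\gamma$ for $|y|\le d(x_j)/r_j$.

The function $v_j$ solves \eqref{e1} with rescaled data $A_j,f_j$, and
$$(1+|q_j|)[A_j]_{C^\gamma}\le C\eps_j,\qquad |f_j|\le C\eps_j^{p-1}.$$
The $C^\gamma$ seminorm of the tangential gradient of the Dirichlet datum is at most $C\eps_j$. The same holds for the rescaled Neumann datum $g_j$, which also satisfies $|g_j|\le C|\nabla v_j|$. Along a subsequence, the domains converge to $\R^n$ or to a half-space, and $A_j$ converges to a constant matrix.

\smallskip
\emph{Case I: $q_j$ is bounded.} By Proposition \ref{known}, a subsequence converges in $C^1_{loc}$ to a nonaffine function. After a linear change of variables it contradicts Theorem \ref{liou} or Lemma \ref{half}.

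\smallskip
\emph{Case II: $|q_j|\to\infty$.} Let $\mathbf A_j(y,\xi)$ be the vector field in the equation of $v_j$. Then $w_j=v_j-q_j\cdot y$ solves $-\dv\mathbf B_j(y,\nabla w_j)=|q_j|^{2-p}f_j$, where
$$\mathbf B_j(y,\xi)=|q_j|^{2-p}\big(\mathbf A_j(y,q_j+\xi)-\mathbf A_j(0,q_j)\big).$$
Along a subsequence there is a constant symmetric positive definite matrix $B$ such that $\mathbf B_j-B\xi\to0$ on bounded sets, in $C^1$ with respect to $\xi$ and in $C^\gamma$ with respect to $y$. Since $\nabla w_j$ is locally bounded, on each ball we may multiply this difference by a cutoff in $\xi$ and apply Proposition \ref{known} with $m=0$.

The boundary data of $w_j$ are locally bounded and their seminorms tend to zero. So a subsequence converges in $C^1_{loc}$ to a nonaffine solution of $\dv(B\nabla w)=0$ with $|\nabla w|\le2(1+|y|)^\gamma$. If there is a boundary, $w$ has affine Dirichlet data or constant conormal data. After changing variables, subtracting an affine function and reflecting, we obtain a nonaffine entire harmonic function of subquadratic growth. This is impossible.\qed

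\section{Flatness at large scales}\label{s4}

From now on $p\ge3$, so that $\kappa\ge1$, and $C,c$ denote positive absolute constants.

\begin{theorem}\label{T4}
There are absolute constants $\alpha_*,c_1>0$ with the following property. Let $0<\alpha\le\alpha_*$, and let $u$ be $p$-harmonic in $\R^n$, with $\nabla u$ unbounded and $|\nabla u|\le M(1+|x|)^\alpha$. Then for some $a,b>0$ the function $\tilde u(x)=b\,u(ax)$ is $\alpha^{c_1}$-flat and $|\nabla\tilde u(0)|\le1/4$.
\end{theorem}

For an entire $p$-harmonic function $u$, put
$$U^+(x,s)=\max_{\overline B_s(x)}u,\qquad U^-(x,s)=\min_{\overline B_s(x)}u,\qquad S=U^+-U^- .$$

\begin{lemma}\label{sub}
The functions $U^+$ and $-U^-$ are subharmonic for $\Delta_x+\kappa\,\partial_s^2$ in $\R^n\times(0,\infty)$.
\end{lemma}

\begin{proof}
It suffices to check that $U^+$ is a viscosity subsolution. Let $\phi$ touch $U^+$ from above at $(x_0,s_0)$. If $u$ is constant in $B_{s_0}(x_0)$, then $\phi$ has a local minimum at $(x_0,s_0)$ and there is nothing to prove.

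Otherwise the maximum is attained at a point $y_0=x_0+s_0\nu$ with $|\nu|=1$. By Hopf's lemma, $\nabla u(y_0)$ is a positive multiple of $\nu$. The function $(x,s)\mapsto u(x+s\nu)$ lies below $\phi$ and touches it at $(x_0,s_0)$. Hence $\Delta_x\phi+\kappa\phi_{ss}\ge(\Delta u+\kappa u_{\nu\nu})(y_0)=0$.
\end{proof}

Let $X_t$ be the Brownian motion in $\R^n$ with generator $\frac1{2\kappa}\Delta$ and $X_0=0$, and put $\PP_th(x)=\E h(x+X_t)$. Let $\beta_t$ be an independent standard real Brownian motion. We call $\LL(x,t)$ \emph{caloric} if $\LL(\cdot,t)=\PP_{t'-t}\LL(\cdot,t')$ for $t\le t'$. All functions below have polynomial growth.

Call $F(x,t,s)$ \emph{admissible} if it is a sum of translates in $x$ of $U^+$ and $-U^-$, plus a caloric function multiplied by an affine function of $s$. By Lemma \ref{sub} and optional stopping,
\begin{equation}\label{os}
F(x,t,s)\le\E\,F(x+X_\sigma,t+\sigma,s+\beta_\sigma)
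\end{equation}
for every bounded stopping time $\sigma$ of $\beta$ that does not exceed the first zero of $s+\beta$.

\begin{lemma}\label{fw}
Suppose that $-F$ is admissible, and that $F$ is nonnegative and nondecreasing in $s$ for $0\le s\le5$. If $0<s\le1$, $0<\tau\le1$ and $\tau/2\le t'-t\le\tau$, then
$$\PP_{t'-t}F(\cdot,t',4)(x)\le e^{C/\tau}\,\frac{F(x,t,s)}s .$$
\end{lemma}

\begin{proof}
Put $h=t'-t$. Apply \eqref{os} to $-F$, stopping at time $h$ or when $s+\beta$ leaves $(0,5)$. Since $\beta$ is independent of $X$, it suffices to show that $s+\beta$ stays in $(0,5)$ up to time $h$ and ends above $4$ with probability at least $se^{-C/\tau}$.

With probability at least $cs$, the path stays in $(0,3)$ up to time $h/2$ and ends above $\sqrt h$. By the Cameron--Martin formula, with probability at least $e^{-C/h}$ it then remains within $\sqrt h/2$ of the linear path that reaches $9/2$ at time $h$.
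\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\delta=\sqrt\alpha$. Let $\tau\in(0,1/2]$ be a number depending only on $\delta$, to be fixed in Step 4, and put $T=2\tau$.

\smallskip
\emph{Step 1: a caloric bound for the gradient.} For $\lambda>0$ put
$$N_\lambda(x)=\sup_y|\nabla u(x+y)|\,e^{-\lambda|y|}.$$
The function $\log N_\lambda$ is $\lambda$-Lipschitz, and $S(x,s)\le2se^{\lambda s}N_\lambda(x)$.

Apply \eqref{os} to $S$, stopping at time $t$ or at the first zero of $s+\beta$. Divide by $2s$ and let $s\to0$. The explicit heat kernel of the half-line gives
$$|\nabla u(x)|\le\PP_tN_\lambda(x)\int_0^\infty e^{\lambda r}\sqrt{2/\pi}\;t^{-3/2}r^2e^{-r^2/2t}\,dr .$$
The integral is at most $1+C\lambda$ if $\lambda,t\le1$. Since $\PP_tN_\lambda(x+y)\le e^{\lambda|y|}\PP_tN_\lambda(x)$, we obtain
\begin{equation}\label{Nsub}
N_\lambda\le(1+C\lambda)\,\PP_tN_\lambda\qquad(\lambda,t\le1).
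\end{equation}

We now choose the scale. As $\nabla u$ is unbounded, there is $\lambda_*$ with $N_{\lambda_*}(0)\ge4|\nabla u(0)|$. Put $k(\lambda)=\PP_{T\delta^2/\lambda^2}N_\lambda(0)$. By the growth assumption, $\lambda^{2\alpha}k(\lambda)$ is bounded on $(0,\lambda_*]$. Choose $\lambda_1$ in this interval at which it is within a factor $1+\delta$ of its supremum, and replace $u$ by $\lambda_1u(\cdot/\lambda_1)$. Then
$$k(\delta)\le(1+\delta)\delta^{-2\alpha}k(1)\le(1+C\delta)k(1),\qquad N_\delta(0)\ge4|\nabla u(0)| .$$

By \eqref{Nsub}, for a suitable $C$ the caloric function
$$\LL(x,t)=(1+C\delta)\,\PP_{T-t}N_\delta(x),\qquad0\le t\le T,$$
satisfies $\LL(x,t)\ge e^{10\delta}N_\delta(x)$. Multiply $u$ by a constant so that $\LL(0,0)=1$. With $t_0=T\delta^2$ we then have
\begin{equation}\label{ceil}
|\nabla u|\le\LL(x,t)\ \text{ in }B_{10}(x),\qquad\E N_1(X_{t_0})\ge1-C\delta,\qquad|\nabla u(0)|\le\tfrac14 .
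\end{equation}
Also $|\nabla\LL|\le\delta\LL$ and $\E\LL(X_t,t)=1$. The Gaussian Poincar\'e inequality gives $\Var\LL(X_t,t)\le\delta^2\,\E\LL(X_t,t)^2$, and hence
\begin{equation}\label{conc}
\E|\LL(X_t,t)-1|\le2\delta\qquad(0\le t\le T).
\end{equation}

\emph{Step 2: defects of segments.} For fixed $(x,t)$ and $|y|\le10$, put
$$d^\pm(y)=\LL(x,t)|y|\mp\big(u(x\pm y)-u(x)\big),\qquad\DD_e(x,t,\ell)=d^+(\ell e)+d^-(\ell e).$$
These are nonnegative and nondecreasing along rays. For unit vectors $e,e'$ we have
\begin{equation}\label{geo}
\LL|e-e'|^2\le2\big(d^+(2e)+d^-(2e')\big),\qquad d^\pm(e)\le d^\pm(2e')+\LL|e-e'|^2 .
\end{equation}
The first inequality follows by comparing $u(x+2e)$ with $u(x-2e')$, since $2-|e+e'|\ge|e-e'|^2/4$. The second follows by comparing $u(x\pm e)$ with $u(x\pm2e')$, since $|2e'-e|\le1+|e-e'|^2$.

Let $\mathbf e(x)$ be a Borel choice of unit vector with $u(x+2\mathbf e(x))=U^+(x,2)$. Put $Y(x,t)=4\LL(x,t)-S(x,2)$. Then $Y=d^+(2\mathbf e(x))+d^-(2e')$ for some unit vector $e'$, and \eqref{geo} gives
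\begin{equation}\label{DY}
\DD_{\mathbf e(x)}(x,t,1)\le3Y(x,t).
\end{equation}

\emph{Step 3: typical points lie on segments of almost maximal slope.} We claim that
\begin{equation}\label{infl}
\PP_{\tau-t_0}Y(\cdot,\tau)(x)\le e^{C/\tau}\big(\LL(x,t_0)-N_1(x)\big).
\end{equation}
Choose $y$ with $N_1(x)=|\nabla u(x+y)|e^{-|y|}$. If $|y|>1$, then $N_1(x)\le e^{-1/2}\LL(x,t_0)$, and the claim follows from $Y\le4\LL$.

If $|y|\le1$, apply Lemma \ref{fw} to $F=2s\LL(\cdot,t)-S(\cdot+y,s)$ and let $s\to0$. Since $Y\le F(\cdot,\cdot,4)+2|y|\LL$, the left-hand side of \eqref{infl} is at most
$$e^{C/\tau}\big(\LL(x,t_0)-|\nabla u(x+y)|\big)+2|y|\LL(x,t_0).$$
The difference $\LL(x,t_0)-N_1(x)$ dominates both $\LL(x,t_0)-|\nabla u(x+y)|$ and $\frac12|y|\LL(x,t_0)$. This proves the claim.

By \eqref{ceil}, \eqref{DY} and \eqref{infl}, the random direction $e_1=\mathbf e(X_\tau)$ satisfies
\begin{equation}\label{first}
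\E\,\DD_{e_1}(X_\tau,\tau,1)\le e^{C/\tau}\delta .
\end{equation}

\emph{Step 4: the direction is almost deterministic.} For a unit vector $e$, let
$$F(x,t,s)=(1+2s)\LL(x,t)-U^+(x+\tfrac e2,s)+U^-(x-\tfrac e2,s).$$
This function satisfies the hypotheses of Lemma \ref{fw}, and $F(x,t,\frac12)\le\DD_e(x,t,1)$. We check that
\begin{equation}\label{DF}
\DD_e(x,t,2)\le7F(x,t,4).
\end{equation}
Write $U^+(x+\frac e2,4)=u(x+y)$ with $y=\frac e2+4\omega$ and $|\omega|=1$, and put $\eta=1-e\cdot\omega$. Then $|y|\le\frac92-\frac49\eta$ and $|y-2e|\le\frac52+\frac{12}5\eta$. So $F^+:=\frac92\LL-u(x+y)+u(x)$ is at least $\frac49\eta\LL$, and
$$d^+(2e)\le F^++\tfrac{12}5\eta\LL\le7F^+ .$$
Adding the symmetric inequality for $d^-$ gives \eqref{DF}.

Conditioning on $X_\tau$ and using Lemma \ref{fw} and \eqref{first}, we get
\begin{equation}\label{second}
\E\,\DD_{e_1}(X_T,T,2)\le e^{C_1/\tau}\delta
\end{equation}
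with an absolute $C_1\ge1$. We now fix $\tau=2C_1/\log(1/\delta)$, so that the right-hand side equals $\sqrt\delta$.

Let $e_2=\mathbf e(X_T)$. At $(X_T,T)$ we have $d^+(2e_2)\le d^+(2e_1)$, so \eqref{geo} gives $\LL|e_1-e_2|^2\le2\DD_{e_1}(X_T,T,2)$. Together with \eqref{conc}, this yields $\E|e_1-e_2|^2\le C\sqrt\delta$.

The vector $e_2$ is a symmetric function of the independent, identically distributed variables $X_\tau$ and $X_T-X_\tau$, while $e_1$ depends only on the first of them. The Efron--Stein inequality \cite{EfS} gives
$$\E|e_2-\E e_2|^2\le2\,\E\big|e_2-\E(e_2\mid X_\tau)\big|^2\le2\,\E|e_2-e_1|^2\le C\sqrt\delta .$$
Hence there is a nonrandom unit vector $e$ with $\E|e_1-e|^2\le C\sqrt\delta$. By \eqref{geo}, \eqref{conc} and \eqref{second},
\begin{equation}\label{third}
\E\,\DD_e(X_T,T,1)\le C\sqrt\delta .
\end{equation}

\emph{Step 5: a caloric bound for the defect.} The function
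$$\Gamma(x,t,s)=U^+(x-e,s)-U^-(x+e,s)+2(1-s)\LL(x,t)$$
is admissible. It satisfies $\DD_e(x,t,\frac12)\le\Gamma(x,t,\frac12)$, and $\Gamma\le\DD_e(x,t,1)\le4\LL$ for $0\le s\le1$.

Apply \eqref{os} from $s=\frac12$, stopping when the time variable reaches $T$ or when $s+\beta$ leaves $(0,1)$. The second event has probability at most $2e^{-1/(16\tau)}$. Therefore the caloric function
$$\MM(\cdot,t)=\PP_{T-t}\Big[\DD_e(\cdot,T,1)+8e^{-1/(16\tau)}\LL(\cdot,T)+|\LL(\cdot,T)-1|\Big]$$
satisfies
\begin{equation}\label{maj}
\DD_e(x,t,\tfrac12)\le\MM(x,t),\qquad|\LL(x,t)-1|\le\MM(x,t).
\end{equation}
Put $m=\delta^{1/(64C_1)}$. If $\alpha_*$ is small, then $18m<\tau$, and \eqref{conc} and \eqref{third} give $\MM(0,0)\le m/2$.

\smallskip
\emph{Step 6: the gauge.} Define
$$\chi_0(x)=\min\big\{\MM(z,t)+\tfrac t2+|x-z|^2:\ z\in\R^n,\ 0\le t\le T\big\}.$$
Then $\chi_0(0)\le m/2$, the function $\chi_0-|x|^2$ is concave, and $\sqrt{\chi_0}$ is $1$-Lipschitz.

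Suppose that $\chi_0(x)\le18m$, and let $(z,t)$ be a minimizer. Then $t<T$, so $\partial_t\MM(z,t)\ge-\frac12$ and
$$\Delta\MM(z,t)=-2\kappa\,\partial_t\MM(z,t)\le\kappa .$$
Up to an additive constant, $\MM(\cdot+z-x,t)$ touches $\chi_0$ from above at $x$. Hence $\Delta\chi_0\le\kappa$ in $\{\chi_0<18m\}$ in the viscosity sense, and therefore in the sense of distributions.

For the same $x$ and $(z,t)$ we have $\MM(z,t)\le18m$ and $|x-z|^2\le18m$. By \eqref{ceil} and \eqref{maj}, $|\nabla u|\le1+18m$ in $B_1(x)$. Compare $u(x\pm\frac e4)$ with $u(z\pm\frac e2)$, and note that
$$|\tfrac e4+z-x|+|\tfrac e4-z+x|\le\tfrac12+4|x-z|^2 .$$
By \eqref{maj} we get $u(x+\frac e4)-u(x-\frac e4)\ge\frac12-Cm$. Together with the gradient bound, this implies
$$u(x+\sqrt m\,e)-u(x-\sqrt m\,e)\ge2\sqrt m\,(1+18m)-Cm .$$

Let $\chi_1$ be a mollification of $\chi_0$ with radius $\sqrt m/10$, and put
$$\chi(x)=\frac{\chi_1(\sqrt m\,x)}m,\qquad\tilde u(x)=\frac{u(\sqrt m\,x)}{\sqrt m\,(1+18m)}.$$
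If $\chi(x)<16$, then $\chi_0<18m$ in the ball of radius $\sqrt m/10$ about $\sqrt m\,x$. So $\chi$ is a gauge, $\tilde u$ is $C\sqrt m$-flat, and $|\nabla\tilde u(0)|\le1/4$. Finally, $C\sqrt m\le\alpha^{c_1}$ for suitable absolute $c_1$ and $\alpha_*$.
\end{proof}

\section{Flat solutions are nondegenerate}\label{s5}

\begin{theorem}\label{T5}
There is an absolute constant $c_2>0$ such that, if $u$ is $\eps$-flat in the direction $e$ with $\eps\le c_2(\log p)^{-720}$, then $|\nabla u(0)-e|\le1/2$.
\end{theorem}

Throughout this section $u$, $e$ and $\chi$ are as in Definition \ref{flat}. Since $\chi\ge0$ and $D^2\chi\le2I$, we have $|\nabla\chi|^2\le4\chi$. Thus $B_s(x)\subset\Om_{r+s}$ for $x\in\Om_r$.

For $1\le r<r+\rho\le3$, we use the cutoff $\psi=\rho^{-3}(\chi-r^2)_+^3$. It vanishes in $\Om_r$ and is at least $1$ on $\partial\Om_{r+\rho}$. In $\Om_{r+\rho}$ it satisfies
\begin{equation}\label{cut}
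\psi\le C,\qquad|\nabla\psi|^2\le C\rho^{-2}\psi,\qquad D^2\psi\le C\rho^{-2}I,\qquad\Delta\psi\le C\kappa\rho^{-2}.
\end{equation}

Put $w(x)=u(x)-e\cdot x$ and
$$\DD(x,\ell)=2\ell-u(x+\ell e)+u(x-\ell e),\qquad G_r(\ell)=\sup_{\Om_r}\DD(\cdot,\ell).$$
For $x\in\Om_3$ and $\ell\le1$, the defect $\DD(x,\ell)$ is nonnegative and nondecreasing in $\ell$. For $|z|\le1$ we also have
\begin{equation}\label{mod}
|w(x\pm\ell e)-w(x)|\le\DD(x,\ell),\qquad|w(x+z)-w(x)|\le\DD(x,\ell)+\frac{|z|^2}{2\ell}.
\end{equation}
The second inequality follows by comparing $u(x+z)$ with $u(x\mp\ell e)$ and using $|\ell e\pm z|\le\ell\pm e\cdot z+|z|^2/2\ell$. Finally, put
$$\Gamma_a(x,s)=U^+(x-ae,s)-U^-(x+ae,s)+2(a-s).$$

\begin{lemma}\label{cvx}
Let $1\le r<r+\rho\le3$ and $0<\ell<a\le s_1\le\frac12$. Put $M=G_{r+\rho}(a)$, and let $M'\ge0$ satisfy $\Gamma_a(\cdot,s_1)\le M'$ in $\Om_{r+\rho}$. Then
$$G_r(\ell)\le\Big(1-\frac{a-\ell}{s_1}+\frac{Cs_1^2}{\rho^2}\Big)M+\frac{a-\ell}{s_1}\,M' .$$
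\end{lemma}

\begin{proof}
In $\Om_{r+\rho}\times(0,s_1)$ we have $\Gamma_a(x,s)\le\DD(x,a)\le M$, and $\Gamma_a$ is subharmonic for $\Delta_x+\kappa\partial_s^2$. By \eqref{cut}, the function
$$\Big(1-\frac s{s_1}\Big)M+\frac s{s_1}M'+M\psi(x)+\frac{CM}{\rho^2}\,s(s_1-s)$$
is superharmonic there, and it dominates $\Gamma_a$ on the boundary. By the maximum principle for bounded functions in a slab, it dominates $\Gamma_a$ inside. It remains to note that $\DD(x,\ell)\le\Gamma_a(x,a-\ell)$.
\end{proof}

\begin{lemma}\label{hold}
If $1\le r<r+\rho\le3$ and $0<t\le\ell\le c\rho$, then $G_r(t)\le C(t/\ell)^{1/8}G_{r+\rho}(\ell)$.
\end{lemma}

\begin{proof}
If $|z+e|\le3$, then
$$\tfrac59|z|+\tfrac49|z+6e|\le\frac{5(|z|^2+4)+|z+6e|^2+64}{36}=\frac{6|z+e|^2+114}{36}\le\frac{14}3 .$$
Take the combination with weights $\frac59,\frac49$ of the bounds $u(x+az)\le u(x)+a|z|$ and $u(x+az)\le u(x-6ae)+a|z+6e|$. This gives
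$$U^+(x-ae,3a)\le u(x)+2a+\tfrac49\big(6a-u(x)+u(x-6ae)\big).$$
With the symmetric bound for $U^-$, we get $\Gamma_a(x,3a)\le\frac49\DD(x,6a)$.

Let $r(t)=r+\rho\sqrt{t/\ell}$ and $\tilde G(t)=G_{r(t)}(t)$, which is nondecreasing in $t$. For $a\le\ell/6$, apply Lemma \ref{cvx} with $s_1=3a$ on the domains $\Om_{r(0.9a)}\subset\Om_{r(a)}$:
$$\tilde G(0.9a)\le\Big(\frac{29}{30}+\frac{C\ell^2}{\rho^2}\Big)\tilde G(a)+\frac1{30}\cdot\frac49\,\tilde G(6a).$$
We have $\frac49\cdot6^{1/8}<0.56$ and $\frac{29.56}{30}<0.986<0.9^{1/8}$. So if $c$ is small, a bound $\tilde G(t)\le Qt^{1/8}$ at $t=a$ and $t=6a$ implies the same bound at $t=0.9a$. With $Q=(0.15\ell)^{-1/8}\tilde G(\ell)$ the bound holds on $[0.15\ell,\ell]$, and hence on $(0,\ell]$.
\end{proof}

The exponent $1/8$ serves only as a modulus of continuity. The next lemma shows that second differences orthogonal to $e$ scale linearly, up to a small additive error. Write $\delta^2_zw(x)=w(x+z)+w(x-z)-2w(x)$.

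\begin{lemma}\label{three}
Let $0<\theta\le c$, $\mu=\theta^{60}$, $0<\ell\le\mu^2$, $0\le B\le1$ and $1\le r\le3-3\theta$. Suppose that $G_{r+3\theta}(\ell)\le\mu\ell$, and that $|\delta_z^2w|\le B\mu\ell$ in $\Om_{r+3\theta}$ for all $z\perp e$ with $|z|=\sqrt\mu\,\ell$. Then in $\Om_r$
$$|\delta^2_zw|\le\Big(B\frac{|z|}{\sqrt\mu\,\ell}+\theta\Big)\mu\ell\qquad\text{for all }z\perp e,\ |z|\le\sqrt\mu\,\ell .$$
\end{lemma}

\begin{proof}
The hypotheses are invariant under $(u,e)\mapsto(-u,-e)$, so it suffices to prove the upper bound. Take $e=e_n$, write $y=(y',y_n)$, and put
$$Jy=\ell(\sqrt\mu\,y',y_n),\qquad v(y)=\frac{w(Jy)}{\mu\ell}.$$
Let $\psi$ be the cutoff for $\Om_r\subset\Om_{r+\theta}$. By Lemma \ref{hold} and \eqref{mod},
\begin{equation}\label{vmod}
|v(y+k)-v(y)|\le C|k|^{1/8}
\end{equation}
whenever $|k|\le1$ and $Jy$ is within distance $2\ell$ of $\Om_{r+\theta}$.

Let $\eta=\theta^{16}$ and $\omega(t)=Bt+\frac\theta4(3t-t^2)$. On $[0,1]$ we have $\omega\le Bt+\theta/2$, $\omega'\ge\theta/4$ and $\omega''=-\theta/2$. For $\epsilon>0$ consider
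$$\Psi=v(y_1)+v(y_2)-2v(y_0)-\omega(|z|)-\frac{|k_1|^2+|k_2|^2}{2\eta}-C_2\psi(Jy_0)-\epsilon|y_0|^2,$$
where $y_1=y_0+z+k_1$ and $y_2=y_0-z+k_2$. The variables range over $Jy_0\in\overline{\Om_{r+\theta}}$, $z\perp e$, and $|z|,|k_1|,|k_2|\le1$.

If the upper bound fails, then for all small $\epsilon$ the function $\Psi$ attains a maximum larger than $\theta/2$. By \eqref{vmod}, setting $k_1=k_2=0$ lowers $\Psi$ by at most $C\eta^{1/15}\le\theta/4$. So at the maximum $0<|z|<1$. Also $v(y_1)+v(y_2)-2v(y_0)\le C$. So $|k_i|<1$, and $Jy_0\in\Om_{r+\theta}$ if the absolute constant $C_2$ is large. Moreover $\epsilon|y_0|^2\le C$. Below, $o(1)$ refers to $\epsilon\to0$ with everything else fixed.

Put $q_i=\nabla v(y_i)$ and $\hat z=z/|z|$. The first-order conditions and \eqref{cut} give
$$q_i=k_i/\eta\ \ (i=1,2),\qquad q_1'-q_2'=\omega'\hat z,\qquad|q_1+q_2-2q_0|\le C\mu+o(1).$$
In particular $|q_i|\le2/\eta$ for $i=0,1,2$. At $x_i=Jy_i$ we have $\nabla u=(\sqrt\mu\,q_i',1+\mu q_{i,n})$, whose length is $1+O(\mu\eta^{-2})$. So \eqref{nd} holds at the three points, and the unit normals $\nu_i$ satisfy
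$$V_i:=\ell J^{-1}\nu_i=(q_i',1)+O(\mu\eta^{-3}).$$

We use two second variations. Put $\Sigma h=h(x_1)+h(x_2)-2h(x_0)$. Translating the three points together along each coordinate axis and summing, we get
\begin{equation}\label{v1}
(\mu\ell)^{-1}\,\Sigma\Delta u\le C\kappa\theta^{-2}+o(1).
\end{equation}
Next, move the variables with the constant velocities
$$\dot y_0=V_0,\qquad\dot z=\tfrac12\omega'\hat z,\qquad\dot k_1=V_1-V_0-\dot z,\qquad\dot k_2=V_2-V_0+\dot z .$$
Then $x_i$ moves with velocity $\ell\nu_i$, and $z$ moves radially with speed at least $\theta/8$. By the first-order conditions, $|\dot k_i|\le C\mu\eta^{-3}+o(1)$. Hence
\begin{equation}\label{v2}
\ell^2(\mu\ell)^{-1}\,\Sigma u_{\nu\nu}\le-\frac{\theta^3}{128}+C\mu^2\eta^{-7}+C\ell^2\theta^{-2}+o(1).
\end{equation}
Multiply \eqref{v1} by $\ell^2/\kappa$ and add \eqref{v2}. By \eqref{nd} the left-hand sides cancel, which leaves $0\le-\theta^3/128+C\theta^8$. This is false for small $\theta$.
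\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Let $N=\lceil\log_2p\rceil$ and $\theta=c_3N^{-3}$, where $c_3$ is a small absolute constant. Put
$$\mu=\theta^{60},\qquad\ell_i=2^{-i}\mu^2,\qquad r_i=3-4i\theta\qquad(0\le i\le N).$$
Then $r_N\ge2$. We choose $c_2$ so that $\eps\le\mu^4$.

\smallskip
\emph{Step 1: flatness persists for $N$ scales.} Let $B_i$, $W_i$ and $H_i$ be the smallest numbers such that, for $x\in\Om_{r_i}$ and $z\perp e$,
\begin{align*}
|\delta_z^2w(x)|&\le B_i\mu\ell_i&&\text{if }|z|=\sqrt\mu\,\ell_i,\\
|w(x+z)-w(x)|&\le W_i\mu\ell_i&&\text{if }|z|\le\sqrt\mu\,\ell_i,\\
\DD(x,\ell_i)&\le H_i\mu\ell_i .
\end{align*}
By flatness and \eqref{mod} with $\ell=1$, we have $H_0,W_0\le\theta$ and $B_0\le2\theta$. We claim that if $B_i,W_i,H_i\le1$, then
\begin{equation}\label{rec}
B_{i+1}\le B_i+2\theta,\qquad W_{i+1}\le W_i+\tfrac12B_i+\theta,\qquad H_{i+1}\le H_i+4W_i+3\theta .
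\end{equation}
The first inequality follows from Lemma \ref{three}. The second follows from the same lemma and the identity
$$2\big(w(x+z)-w(x)\big)=w(x+2z)-w(x)-\delta^2_zw(x+z).$$

For the third, write $\ell=\ell_i$ and let $x\in\Om_{r_{i+1}+\theta}$. Every point of $\overline B_\ell(x-\ell e)$ has the form $x+z-te$, with $z\perp e$, $0\le t\le2\ell$ and $|z|^2\le2\ell t$. By Lemma \ref{hold},
$$u(x+z-te)-u(x+z)\le-t+C\mu\ell\,(t/\ell)^{1/8}\le-\tfrac t2+C\mu^{8/7}\ell\le-\tfrac t2+\theta\mu\ell .$$
Subdividing the segment from $x$ to $x+z$, we get
$$u(x+z)-u(x)\le W_i\mu\ell+W_i\sqrt\mu\,|z|\le2W_i\mu\ell+\tfrac t2 .$$
Thus $U^+(x-\ell e,\ell)\le u(x)+(2W_i+\theta)\mu\ell$. With the symmetric bound for $U^-$, this gives $\Gamma_\ell(x,\ell)\le(4W_i+2\theta)\mu\ell$. Lemma \ref{cvx}, with $a=s_1=\ell$ and $\rho=\theta$, now bounds $G_{r_{i+1}}(\ell/2)$ as required.

By induction, \eqref{rec} gives
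$$B_i\le2(i+1)\theta,\qquad W_i\le(i+1)^2\theta,\qquad H_i\le3(i+1)^3\theta .$$
These are at most $1$ for $i\le N$ if $c_3$ is small. Hence $G_2(\ell_N)\le\mu\ell_N$. Put $h=\ell_N/20$. By \eqref{mod},
\begin{equation}\label{small}
|w(x+z)-w(x)|\le h/20\qquad\text{for }x\in\Om_2,\ |z|\le h .
\end{equation}
Also $\kappa h^2\le\mu^4$, because $2^N\ge p$.

\smallskip
\emph{Step 2: doubling of variables.} Let $\psi$ be the cutoff for $\Om_1\subset\Om_2$, so that $\psi(0)=0$. Let $\omega(t)=\frac t2-\frac{t^{3/2}}{6\sqrt h}$. On $(0,h]$ we have $\frac14\le\omega'\le\frac12$ and $\omega''\le-\frac1{8h}$, and $\omega(h)=h/3$.

Suppose that $|\nabla w(0)|>\frac12$. Then for $\epsilon>0$ the function
$$\Psi(x,y)=w(y)-w(x)-\omega(|y-x|)-h\psi(x)-\epsilon|x|^2$$
attains a positive maximum over $x\in\overline{\Om_2}$, $|y-x|\le h$. By \eqref{small}, at the maximum $x\in\Om_2$ and $0<t:=|y-x|<h$. Since $|\nabla w|\le2$, we also have $h\psi(x)+\epsilon|x|^2\le2t$.

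With $\hat z=(y-x)/t$, the first-order conditions and \eqref{cut} give
$$\nabla u(y)=e+\omega'\hat z,\qquad|\nabla u(x)-\nabla u(y)|^2=|h\nabla\psi+2\epsilon x|^2\le C(h+\epsilon)\,t .$$
So $|\nabla u(y)|\ge\frac12$, and $\nabla u(x)\ne0$ for small $\epsilon$. The unit normals satisfy $|\nu_x-\nu_y|^2\le C(h+\epsilon)t$.

Complete $\hat z$ to an orthonormal basis $\hat z,b_2,\dots,b_n$. Add the second derivatives of $\Psi$ in the directions
$$(\hat z,-\hat z),\qquad(b_j,b_j)\ \ (2\le j\le n),\qquad\sqrt\kappa\,(\nu_x,\nu_y).$$
The sum is nonpositive, and the terms containing $D^2u$ cancel by \eqref{nd}. Hence
\begin{align*}
\frac1{2h}\le-4\omega''&\le\kappa\,\frac{\omega'}t\,|\nu_x-\nu_y|^2+h\big(\Delta\psi+\kappa\,\psi_{\nu_x\nu_x}\big)+2\epsilon(n+\kappa)\\
&\le C\kappa(h+\epsilon)+2\epsilon(n+\kappa).
\end{align*}
Letting $\epsilon\to0$ gives $1\le C\kappa h^2\le C\mu^4$, which is false if $c_3$ is small. Therefore $|\nabla u(0)-e|\le\frac12$.
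\end{proof}

\end{document}
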